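\documentclass[a4paper,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage{hyperref}
\setlist[enumerate]{label=\textup{(\alph*)},itemsep=1ex}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ass}[thm]{Assumption}
\numberwithin{equation}{section}

\def\Z{\mathbb{Z}}\def\Q{\mathbb{Q}}\def\C{\mathbb{C}}\def\A{\mathbb{A}}
\def\Gm{\mathbb{G}_m}
\def\cB{\mathcal{B}}\def\cS{\mathcal{S}}\def\cO{\mathcal{O}}\def\cE{\mathcal{E}}
\def\fs{\mathfrak{s}}\def\fb{\mathfrak{b}}\def\fg{\mathfrak{g}}
\def\al{\alpha}\def\be{\beta}\def\ga{\gamma}\def\de{\delta}\def\la{\lambda}
\def\BM{\mathrm{BM}}\def\vir{\mathrm{vir}}\def\inv{\mathrm{inv}}
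\def\pl{\mathrm{pl}}\def\sst{\mathrm{ss}}
\def\git{/\!\!/}
\DeclareMathOperator\Aut{Aut}\DeclareMathOperator\Map{Map}
\DeclareMathOperator\Res{Res}\DeclareMathOperator\Lie{Lie}
\DeclareMathOperator\Hom{Hom}\DeclareMathOperator\Ext{Ext}
\DeclareMathOperator\rk{rk}\DeclareMathOperator\Sym{Sym}

\begin{document}

\title[Regularized degrees and wall-crossing]{Regularized degrees on Artin stacks and\\ the wall-crossing conjecture of\\ Gross, Joyce and Tanaka}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a degree map on the pure Borel--Moore homology of an Artin stack that has a proper good moduli space and a norm on graded points, and we compute its change under variation of stability by iterated residues. The stack may be singular and need not be a global quotient.

For quasi-smooth stacks this gives invariant classes in ordinary homology, and the residues become projective Euler operations.

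As an application, we prove the wall-crossing formula conjectured by Gross, Joyce and Tanaka for all quasi-smooth moduli stacks of semistable objects with proper good moduli spaces. No framing functor is needed, so the result applies to Bridgeland stability conditions.
\end{abstract}

\maketitle

\section{Introduction}
\label{s1}

A proper moduli space of stable objects with a perfect obstruction theory has a virtual class in ordinary homology. When there are strictly semistable objects, one has instead an Artin stack with infinite stabilizers. Its virtual class lies in Borel--Moore homology and cannot be integrated. Gross--Joyce--Tanaka \cite{GJT} conjectured that there are nevertheless canonical classes in the ordinary homology $H_*(M^\pl)$ of the moduli stack of objects modulo scalars, and that their dependence on the stability condition is given by a universal formula in a Lie bracket. This bracket was proposed by Joyce \cite{Joy18} and constructed in general by Upmeier \cite{Upm} from his projective Euler operation. The purpose of this paper is to construct the classes and to prove the formula under hypotheses that concern only the moduli stack itself.

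Extending the work of Mochizuki \cite{Moc} on surfaces, Joyce \cite{Joy21} proved the conjecture for abelian categories with \emph{framing functors}, that is, faithful exact functors from the semistable objects to vector spaces, assuming that various auxiliary moduli spaces of framed objects are proper. Such functors exist for sheaves and for quiver representations, but they are not known to exist for general hearts in derived categories. Karpov--Moreira \cite{KM1} removed this hypothesis from the K-theoretic version of the theory, but their comparison with homology classes again uses a framing functor; see also \cite{KM2}. For stacks that do not parametrize objects of a linear category, Bu \cite{Bu} has generalized Joyce's vertex algebras in anticipation of a theory of homological invariants. To our knowledge, these invariants had not been constructed.

We will show that the problem can be solved without reference to categories or obstruction theories. Consider $X=[\A^n/\Gm]$ and the Borel--Moore class $t^{n-1}\cap[X]$ of degree zero, where $t$ is the equivariant parameter. The two GIT quotients $\mathbb P^{n-1}$ and $\emptyset$ give it the degrees $1$ and $0.$ The difference is the residue of the localized class $t^{n-1}/t^n,$ and we assign to the class a weighted average of the two degrees. A general stack has no such quotients, but it has proper covers which do. We subtract from the degrees on these quotients the residues that account for their jumps. The remainder is independent of all choices and descends to $X.$

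To state the result, we need some terminology. Our stacks are of finite type over $\C$ with affine diagonal, and coefficients are rational. A \emph{linear form}, respectively a \emph{norm}, on $X$ is a locally constant function $\Map(B\Gm,X)\to\Q$ that is linear, respectively a positive definite quadratic form, on the cocharacters of every torus in every stabilizer; see \cite{HL}. We call $X$ \emph{complete} if it has a proper good moduli space and admits a norm. Every quotient stack admits a norm. A linear form $\ell$ defines a semistable locus $X^\sst(\ell)$ by the Hilbert--Mumford inequality.

A \emph{face} $Z$ of $X$ with torus $S$ is a connected component of the stack of pairs $(x,S\hookrightarrow\Aut(x)),$ rigidified by $S.$ It is a \emph{ray} if $S=\Gm.$ Let $P_k(X)$ be the lowest weight part $W_{-k}H^\BM_k(X),$ which contains all algebraic classes. For each ray we construct a \emph{residue} $\partial_Z\colon P_k(X)\to P_k(Z).$ The weights of the averages are recorded by an \emph{averaging rule}, see Definition~\ref{dfn:rule}. Every complete stack has one. The rule determines operators $R^X_Z(\ell)\colon P_k(X)\to P_k(Z)$ for all faces, which are rational linear combinations of iterated residues.

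\begin{thm}
\label{thmA}
For each complete stack\/ $X$ with an averaging rule there is a \textbf{regularized degree}
\[
 \deg_X\colon P_0(X)\longrightarrow\Q,
\]
characterized by Proposition~\textup{\ref{prop:main}}, with the following properties.
\begin{enumerate}
\item
Normalization:~If\/ $X$ has finite stabilizers, it is a proper Deligne--Mumford stack and\/ $\deg_X$ is the usual degree.
\item
Wall-crossing:~For every linear form\/ $\ell,$ the open substack\/ $U=X^\sst(\ell)$ and all faces of\/ $X$ are complete, and
\begin{equation}
\label{eq:wc}
 \deg_U(\al|_U)=\sum_{\text{faces }Z}\frac{1}{|\Aut Z|}\deg_Z\bigl(R_Z^X(\ell)\,\al\bigr).
\end{equation}
The sum is finite, and the faces with trivial torus contribute\/ $\deg_X(\al).$
\item
Vanishing:~If\/ $X$ is connected and has a central ray, then\/ $\deg_X=0.$
\item
Products:~For a product rule,\/ $\deg_{X_1\times X_2}(\al_1\times\al_2)=\deg_{X_1}(\al_1)\deg_{X_2}(\al_2).$ Here\/ $\deg$ is extended by zero to\/ $P_k$ for\/ $k\neq0.$
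\item
Change of rule:~The degree for a second rule is\/ $\sum_Z|\Aut Z|^{-1}\deg_Z\circ\,Q^X_Z,$ where the\/ $Q_Z^X$ are the combinations of iterated residues defined by \eqref{eq:Q}.
\end{enumerate}
\end{thm}

The proof of Theorem~\ref{thmA} occupies \S\ref{s2} and \S\ref{s3}. Now let $X$ be a quasi-smooth derived stack of virtual dimension $d$ whose truncation is complete, and let $[X]^\vir\in P_{2d}(X)$ be its virtual class \cite{Khan}. We define the \emph{invariant class} $[X]_\inv\in H_{2d}(X)$ by
\begin{equation}
\label{eq:inv}
 \langle\eta,[X]_\inv\rangle=\deg_X\bigl(\eta\cap[X]^\vir\bigr),\qquad\eta\in H^{2d}(X).
\end{equation}

\begin{thm}
\label{thmB}
Let\/ $X$ be quasi-smooth and complete, with an averaging rule. Then\/ $[X]_\inv$ is well defined, and it is the usual virtual class if\/ $X$ has finite stabilizers. The faces of\/ $X$ are quasi-smooth, and the following hold.
\begin{enumerate}
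\item
For a ray\/ $Z$ with virtual normal complex\/ $N,$ we have
\[
 \partial_Z\bigl(\eta\cap[X]^\vir\bigr)=\rho_Z(\eta)\cap[Z]^\vir,
\]
where\/ $\rho_Z(\eta)=\Res\bigl(\eta/e(N)\bigr)$ is the projective Euler operation of\/ \textup{\S\ref{s41}}.
\item
For a linear form\/ $\ell$ and the inclusion\/ $j\colon X^\sst(\ell)\to X,$ we have
\[
 j_*[X^\sst(\ell)]_\inv=\sum_{\text{faces }Z}\frac{1}{|\Aut Z|}\,R_Z^X(\ell)^{\mathsf t}\,[Z]_\inv
\]
in\/ $H_*(X),$ where\/ $R_Z^X(\ell)^{\mathsf t}$ is obtained by replacing each\/ $\partial$ by\/ $\rho$ and transposing.
\end{enumerate}
\end{thm}

We prove Theorem~\ref{thmB} in \S\ref{s41}. It applies, for example, to stacks of semistable principal $G$-bundles on a curve and to GIT quotient stacks with strictly semistable points, for every reductive group $G.$

Our main application is the following. Let $M=\coprod_{\al\in K}M_\al$ be the derived moduli stack of objects in a $\C$-linear abelian category $\cB.$ One should think of the semistable objects of a fixed slope for a stability condition $\tau_0,$ possibly on a wall. For an additive map $\ell\colon K\to\Q,$ an object $E$ is \emph{$\ell$-semistable} if $\ell(E)=0$ and $\ell(E')\geqslant0$ for all $E'\subset E.$ These objects form an abelian subcategory with moduli stack $M(\ell).$ Semistability in class $\al$ for a condition $\tau$ near $\tau_0$ is of this form, with $\ell(\be)$ having the sign of $\tau(\al)-\tau(\be).$

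\begin{thm}
\label{thmC}
Let\/ $\cB$ and\/ $M$ be as in Assumption~\textup{\ref{ass:linear}}, so that each\/ $M_\al$ is quasi-smooth and has a proper good moduli space. Then for\/ $\al\neq0$ there are canonical classes\/ $[M_\al]_\inv\in H_{2-2\chi(\al,\al)}(M_\al^\pl)$ with the following properties.
\begin{enumerate}
\item
If all objects of class\/ $\al$ have only scalar automorphisms,\/ $[M_\al]_\inv$ is the virtual class of the proper algebraic space\/ $M^\pl_\al.$
\item
If\/ $\ell(\al)=0,$ then in the graded Lie algebra\/ $H_*(M^\pl)$ of\/ \cite{Upm} we have
\begin{equation}
\label{eq:GJT}
\begin{multlined}
 [M(\ell)_\al]_\inv=\sum_{\al_1+\cdots+\al_n=\al}\tilde U(\al_1,\ldots,\al_n;\ell)\\
 \cdot\bigl[\bigl[\cdots\bigl[[M_{\al_1}]_\inv,[M_{\al_2}]_\inv\bigr],\ldots\bigr],[M_{\al_n}]_\inv\bigr],
\end{multlined}
\end{equation}
where the\/ $\tilde U$ are Joyce's universal coefficients, recalled in\/ \textup{\S\ref{s42}}.
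\end{enumerate}
\end{thm}

Equation \eqref{eq:GJT} is the formula of \cite{GJT} for passing from $\tau_0$ to $\tau.$ Their formula for two stability conditions separated by finitely many such walls follows from the composition law for the coefficients \cite{Joy08}.

\begin{cor}
\label{corD}
Let\/ $\sigma_0$ be a numerical Bridgeland stability condition with the support property on an admissible subcategory of the derived category of a smooth projective variety. Suppose that its stacks of semistable objects are open and of finite type with proper good moduli spaces, and that\/ $\Ext^i(E,E)=0$ for\/ $i>2$ and\/ $E$ semistable. Then these stacks have invariant classes. For each\/ $\al$ and all\/ $\sigma$ sufficiently close to\/ $\sigma_0,$ the class for\/ $\sigma$ is given in terms of those for\/ $\sigma_0$ by \eqref{eq:GJT}.
\end{cor}

Theorem~\ref{thmC} and Corollary~\ref{corD} are proven in \S\ref{s43}. Proper good moduli spaces are supplied by \cite{AHLH,BLMNPS}. The $\Ext$ groups vanish, for instance, for the stability conditions obtained by tilting on a polarized surface $(V,H)$ with $K_V\cdot H\leqslant0.$

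\begin{rem}
Theorem~\ref{thmA} applies to every pure class, but we compute residues only for quasi-smooth virtual classes. We do not treat reduced classes, or the classes for Calabi--Yau fourfolds studied in \cite{BKLT}. Joyce \cite{Joy21} also allows certain weak stability conditions whose stacks have no good moduli space, and these are not covered here.
\end{rem}

We use several known ideas. Residue formulas for the jumps of GIT quotients go back to Jeffrey--Kirwan \cite{JK} and Guillemin--Kalkman \cite{GK}. Faces are taken from Bu--Halpern-Leistner--Ib\'a\~nez N\'u\~nez--Kinjo \cite{BHIK}, and averaging rules play the role of the stability measures in the motivic theory of \cite{BIK}. Descent from proper covers is used as in Kimura \cite{Kim}. The proof of Theorem~\ref{thmB}(a) follows the approach to virtual localization in \cite{AKLPR}. Appendix~\ref{sA} contains the proofs of two facts about proper covers.

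\section{Residue operations}
\label{s2}

In this section, we construct the operators in \eqref{eq:wc}. No good moduli space is needed for this. After the preliminaries in \S\ref{s21}, we define residues in \S\ref{s22} and assemble them into the operators $R$ and $Q$ in \S\ref{s23}.

\subsection*{Conventions}

Stacks are Artin stacks of finite type over $\C$ with affine diagonal, except that mapping stacks and the stacks $M$ are only locally of finite type. Proper \emph{morphisms} of stacks are always representable, and they are \emph{projective} if there is a relatively ample line bundle. We write $\fs$ for the space of rational cocharacters of a torus $S,$ and $\Theta=[\A^1/\Gm]$ for the quotient by the action of weight one. Tate twists are suppressed.

\subsection{Pure homology and faces}
\label{s21}

We use Borel--Moore homology of stacks with its proper pushforwards, quasi-smooth pullbacks, cap products and localization sequences \cite{Khan}. These are compatible with mixed Hodge structures \cite{Tub}. A stack has a stratification by quotient stacks \cite{Kre}, whose homology is computed in each degree by algebraic spaces \cite{EG}. Hence $H_k^\BM(X)$ is finite-dimensional with weights $\geqslant-k.$ Put $P(X)=\bigoplus_kW_{-k}H^\BM_k(X).$ For a closed substack $A\subset X,$ the localization sequence gives an exact sequence
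\begin{equation}
\label{eq:rightexact}
 P(A)\longrightarrow P(X)\longrightarrow P(X\setminus A)\longrightarrow0.
\end{equation}

\begin{dfn}
A \emph{Borel quotient} is a stack $Y=[W/B],$ where $W$ is an algebraic space and $B$ is a connected solvable linear algebraic group. We fix a maximal torus $T\subset B.$ Let $\cS(Y)$ be the finite set consisting of $T$ and the identity components of all intersections of stabilizers $T_w,$ $w\in W.$ It depends on the presentation.
\end{dfn}

A stack that is representable over a Borel quotient is a Borel quotient for the same group. The next two lemmas are proven in Appendix~\ref{sA}.

\begin{lem}
\label{lem:descent}
If\/ $f\colon Y\to X$ is proper and surjective, there is an exact sequence
\[
 P(Y\times_XY)\xrightarrow{\,p_{1*}-p_{2*}\,}P(Y)\xrightarrow{\,f_*\,}P(X)\longrightarrow0.
\]
\end{lem}

\begin{lem}
\label{lem:chow}
Every stack\/ $X$ admits a projective surjection\/ $Y\to X$ from a Borel quotient on which every coherent sheaf is a quotient of a vector bundle.
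\end{lem}

For a torus $S,$ the stack $\Map(BS,X)$ is algebraic and its points are pairs $(x,S\to\Aut(x))$; see \cite{AHR,HL}. The injective homomorphisms form an open and closed substack $\tilde X_S.$ Let $X_S$ be its quotient by the natural action of $BS.$ A \emph{face} is a connected component $Z\subset X_S,$ and $\tilde Z\to Z$ denotes the corresponding $S$-gerbe. Let $\Aut Z$ be the stabilizer of $Z$ in $\Aut(S).$ Sums over faces run over isomorphism classes of pairs $(S,Z).$ A linear form $\ell$ determines a covector $\ell_Z\in\fs^*.$ We often denote a ray by its cocharacter $\la.$ It is \emph{central} if $\tilde Z$ maps isomorphically onto a component of $X.$

Every homomorphism $S\to B$ is conjugate to a unique homomorphism $S\to T.$ The faces of $[W/B]$ are therefore the components of the Borel quotients
\begin{equation}
\label{eq:Borelfaces}
 \bigl[W^S/(Z_B(S)/S)\bigr],\qquad S\subset T,
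\end{equation}
and they have no automorphisms.

If $f\colon Y\to X$ is proper, then $\tilde Y_S$ is the closed substack of $S$-fixed points in $Y\times_X\tilde X_S.$ Hence $Y_S\to X_S$ is proper. It is surjective if $f$ is, by Borel's fixed point theorem. Applying this to Lemma~\ref{lem:chow} gives the following.

\begin{lem}
\label{lem:central}
If\/ $X$ is connected with a central ray\/ $\la,$ the cover in Lemma~\textup{\ref{lem:chow}} can be chosen as a disjoint union of stacks\/ $[W/B]$ in which\/ $\la$ is a central subgroup of\/ $B$ that acts trivially on\/ $W.$
\end{lem}

Suppose that the faces of $X$ are quasi-compact, and let $S'\subset S$ be a subtorus. A face $Z\subset X_S$ determines a face $Z'\subset X_{S'}.$ The map $X_S\to(X_{S'})_{S/S'}$ is a torsor for the discrete torsion-free group $\Hom(S/S',S').$ The stabilizer of a quasi-compact component is finite, hence trivial. So $Z$ is a face of $Z'$ with torus $S/S',$ and all faces of $Z'$ arise in this way.

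\subsection{Residues}
\label{s22}

Let $Y=[W/B]$ and write $H^T(W)=H_*^\BM([W/T]).$ By homotopy invariance, this is $H_*^\BM(Y)$ up to a shift. Let $\la\colon\Gm\hookrightarrow T.$ By the concentration theorem \cite{AKLPR}, the pushforward $i_*\colon H^T(W^\la)\to H^T(W)$ becomes bijective after inverting the characters of $T$ that are nontrivial on $\la.$ A character $t$ with $t(\la)=1$ identifies $H^T(W^\la)$ with $H^{T/\la}(W^\la)[t].$ Expand the inverted characters in descending powers of $t,$ and let $\Res$ be the coefficient of $t^{-1}.$ Since residues are invariant under translation, this does not depend on $t.$ Define
\begin{equation}
\label{eq:residue}
 \partial_\la(\al)=\Res\bigl(e(\fb/\fb^\la)\cap i_*^{-1}\al\bigr),
\end{equation}
where $\fb$ is the adjoint representation. We view this as a class on \eqref{eq:Borelfaces} for $S=\la.$ The map $\partial_\la$ preserves degrees and weights, and $\partial_{-\la}=-\partial_\la.$

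If $h\colon W'\to W$ is smooth and equivariant, then $(W')^\la$ is regularly embedded in $h^{-1}(W^\la),$ and its normal bundle is the moving part $T_h^{\mathrm{mov}}$ of the relative tangent bundle. Base change and the self-intersection formula give
\begin{equation}
\label{eq:smooth}
 e(T_h^{\mathrm{mov}})\cap i_*^{-1}(h^*\al)=(h^\la)^*(i_*^{-1}\al).
\end{equation}

\begin{prop}
\label{prop:residue}
There are unique maps\/ $\partial_Z\colon P(X)\to P(Z),$ for all stacks\/ $X$ and quasi-compact open substacks\/ $Z\subset X_{\Gm},$ that commute with proper pushforward and are given by \eqref{eq:residue} on Borel quotients. They have the following properties.
\begin{enumerate}
\item
They commute with open restriction, with external product by a fixed class, and with Gysin pullback to the fibers of a morphism\/ $X\to\A^1.$
\item
If\/ $h\colon X'\to X$ is smooth and representable and maps\/ $Z'$ isomorphically onto\/ $Z,$ then\/ $\partial_Z(\al)=\partial_{Z'}(e(T_h)\cap h^*\al).$
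\item
The residue at a central ray is zero.
\end{enumerate}
\end{prop}

\begin{proof}
We first show that \eqref{eq:residue} does not depend on the presentation. Two presentations $[W_1/B_1]$ and $[W_2/B_2]$ of $Y$ are dominated by $[W_1\times_YW_2/B_1\times B_2].$ The projection $h$ to $W_1$ is a $B_2$-torsor. For $\la=(\la_1,\la_2)$ we have $T_h^{\mathrm{mov}}=\fb_2/\fb_2^{\la_2},$ whose Euler class is the additional factor in \eqref{eq:residue}. So \eqref{eq:smooth} shows that the third presentation gives the same residue as the first, and by symmetry as the second.

A proper morphism of Borel quotients can be presented by an equivariant proper map for a single group, so it commutes with \eqref{eq:residue}. For general $X,$ choose $f\colon Y\to X$ as in Lemma~\ref{lem:chow} and set $\partial_Z(f_*\al)=f_*\partial_{f^{-1}(Z)}(\al).$ This is well defined by Lemma~\ref{lem:descent}. Fiber products show that it is independent of $Y$ and commutes with all proper pushforwards.

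The operations in (a) and (b) commute with proper pushforward, so we may assume that $X$ is a Borel quotient. Then (a) holds because these operations commute with $i_*$ and with characters, and (b) follows from \eqref{eq:smooth}. For (c), use Lemma~\ref{lem:central}. There $W^\la=W,$ so \eqref{eq:residue} is the residue of a polynomial.
\end{proof}

For the rest of this section, all faces are assumed quasi-compact. A \emph{chain} in a face $Z$ with torus $S$ is a sequence of subtori $S_0\subset\cdots\subset S_k=S$ with isomorphisms $S_i/S_{i-1}\cong\Gm.$ Each of the corresponding faces $Z_i$ is a ray of $Z_{i-1},$ so the chain has an \emph{iterated residue} $P(Z_0)\to P(Z).$

\begin{lem}
\label{lem:chains}
Let\/ $Z$ be a face of\/ $X$ with torus\/ $S.$
\begin{enumerate}
\item
Only finitely many chains in\/ $Z$ have nonzero iterated residue. If\/ $X$ is a Borel quotient and\/ $S\in\cS(X),$ all members of such a chain lie in\/ $\cS(X).$
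\item
Let\/ $S$ be oriented of rank two. For each line in\/ $\fs,$ choose an oriented integral basis\/ $(\la,\la')$ with\/ $\la$ on the line. Then\/ $\sum_{\text{lines}}\partial_{\la'}\circ\partial_\la=0.$
\end{enumerate}
\end{lem}

\begin{proof}
Passing to a proper cover, we may assume $X=[W/B].$

(a) The residue from $S_{i-1}$ to $S_i$ vanishes if $W^{S_{i-1}}=W^{S_i}.$ Otherwise, $S_{i-1}$ is the identity component of $S_i\cap T_w$ for some $w.$ Both claims follow by descending induction on $i.$

(b) By the concentration theorem for $S,$ there are characters $\chi_j$ that are nontrivial on $S$ and a class $\be\in H^T(W^S)$ with $(\prod\chi_j)\,\al=i_*\be.$ The first residue is linear over the characters that are trivial on $\la.$ Hence $\partial_{\la'}\partial_\la\al$ is the iterated residue of $e(\fb/\fb^S)\be/\prod\chi_j.$

Split $T=S\times T'$ and expand each $1/\chi_j$ in powers of the $T'$-component of $\chi_j.$ We obtain a series of homogeneous rational functions $\varphi$ on $\fs$ with coefficients in $H^{T'}(W^S),$ independent of $\la.$ Only the finitely many terms of degree $-2$ contribute. In the coordinates $t_1\la+t_2\la',$ the iterated residue of such a $\varphi$ is the residue of $\varphi\cdot(t_1dt_2-t_2dt_1)$ at the point $[\la]$ of the projective line of $\fs.$ This $1$-form does not depend on the oriented basis, and its residues sum to zero.
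\end{proof}

\subsection{Averaging rules}
\label{s23}

A \emph{step function} on a rational vector space is a function that is defined outside finitely many linear hyperplanes and is constant on their chambers. We identify step functions that agree outside finitely many hyperplanes. For a step function on $\fs^*$ and a primitive cocharacter $\la,$ the \emph{jump across $\la$} is the value on the side $\xi(\la)>0$ minus the value on the side $\xi(\la)<0.$ It is a step function on $\la^\perp=(\fs/\la)^*.$

\begin{dfn}
\label{dfn:rule}
An \emph{averaging rule} on $X$ assigns to each face with torus $S$ and each subtorus $S'\subset S$ a linear functional $\nu$ on the $\Q$-valued step functions on $(\fs/\fs')^*.$ We require $\nu(1)=1$ and invariance under isomorphisms of faces.

Given rules $\nu_i$ on $X_i,$ a \emph{product rule} on $X_1\times X_2$ is a rule such that $\nu(\varphi_1\otimes\varphi_2)=\nu_1(\varphi_1)\nu_2(\varphi_2)$ for all product faces and product subtori.
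\end{dfn}

If all groups $\Aut Z$ are finite, rules and product rules exist: choose a functional for one pair $(Z,S')$ in each isomorphism class and average over its automorphisms. A rule on $X$ induces rules on the faces of $X$ and on all stacks that are proper or open over $X.$ We always use these induced rules.

\begin{prop}
\label{prop:R}
Fix an averaging rule. There are unique step functions\/ $R_Z^X$ on\/ $\fs^*$ with values in\/ $\Hom(P(X),P(Z))$ such that\/ $R^X_Z$ is the restriction map if\/ $S=1,$ and otherwise\/ $\nu(R_Z^X)=0$ and
\begin{equation}
\label{eq:jump}
 \text{the jump of }R_Z^X\text{ across }\la\text{ is }R_Z^{Z_\la}\circ\partial_\la.
\end{equation}
Here\/ $Z_\la$ is the ray determined by\/ $\la.$ The values of\/ $R^X_Z$ are rational linear combinations of iterated residues.
\end{prop}

\begin{proof}
We use induction on the rank of $S.$ By Lemma~\ref{lem:chains}(a), only finitely many of the prescribed jumps are nonzero. A step function with these jumps exists if they sum to zero along a small loop around a general point $\xi$ of each subspace $\fs_2^\perp,$ where $S_2\subset S$ has rank two. The loop crosses $\la^\perp$ twice for each line $\la$ in $\fs_2,$ in opposite directions and on opposite sides of $\fs_2^\perp.$ By \eqref{eq:jump} for $Z_\la,$ the two crossings of a positive loop contribute $-R_Z^{Z_2}(\xi)\partial_{\la'}\partial_\la.$ The sum vanishes by Lemma~\ref{lem:chains}(b). The additive constant is fixed by $\nu(R_Z^X)=0.$
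\end{proof}

\begin{lem}
\label{lem:expand}
Let\/ $Z$ be a face with torus\/ $S.$ For each\/ $S'\subset S,$ let\/ $F_{S'}$ be a step function on\/ $(\fs/\fs')^*$ with values in\/ $\Hom(P(Z'),P(Z)),$ almost all zero. Suppose that the jump of\/ $F_{S'}$ across\/ $\la$ is\/ $F_{S''}\circ\partial_\la,$ where\/ $S''/S'$ is the image of\/ $\la.$ Then there are unique operators\/ $A_{S'},$ almost all zero, with
\[
 F_{S'}(\xi)=\sum_{S'\subset S''\subset S}A_{S''}\circ R_{Z''}^{Z'}(\xi).
\]
\end{lem}

\begin{proof}
Suppose that $A_{S''}$ has been constructed for all $S''\supsetneq S'.$ By \eqref{eq:jump} and the formula for these larger tori, $F_{S'}-\sum_{S''\neq S'}A_{S''}R^{Z'}_{Z''}$ has no jumps. Let $A_{S'}$ be its constant value. Almost all of these vanish by Lemma~\ref{lem:chains}(a).
\end{proof}

We apply this lemma twice. First, let $\ell\in\fs^*$ be arbitrary. Put $F_{S'}(\xi)=R^{Z'}_Z(\ell+\de\xi)$ for $0<\de\ll1$ if $\ell$ vanishes on $\fs',$ and $F_{S'}=0$ otherwise. We denote the resulting operator $A_{S'}$ by $R_Z^{Z'}(\ell),$ so that for general $\xi,$
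\begin{equation}
\label{eq:refine}
 R_Z^X(\ell+\de\xi)=\sum_{\fs'\subset\ker\ell}R_Z^{Z'}(\ell)\circ R_{Z'}^X(\xi).
\end{equation}
This extends $R_Z^X$ to all of $\fs^*.$ It agrees with the previous value if $\ell$ is nonzero on every nontrivial torus in the chains of Lemma~\ref{lem:chains}(a), since then $F_{S'}=0$ for $S'\neq1.$ For a linear form $\ell,$ we abbreviate $R_Z^X(\ell_Z)$ to $R_Z^X(\ell).$

Second, let $\bar R$ be the operators for another rule. Expanding $F_{S'}=R_Z^{Z'}$ in terms of $\bar R$ gives operators $Q_Z^{Z'}$ with $Q_Z^Z=\mathrm{id}$ and
\begin{equation}
\label{eq:Q}
 R_Z^X(\xi)=\sum_{S'\subset S}Q_Z^{Z'}\circ\bar R_{Z'}^X(\xi).
\end{equation}
By Proposition~\ref{prop:residue} and the uniqueness statements, all of these operators commute with open restriction and with proper pushforward. The latter means that $R_Z^X(\ell)\circ f_*=\sum_Cf_*\circ R_C^Y(\ell),$ where $C$ runs over the components of $Y_S$ above $Z,$ and similarly for $Q.$

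\section{Regularized degrees}
\label{s3}

In \S\ref{s31} we collect what we need from geometric invariant theory. The crossing of a simple wall is computed in \S\ref{s32}. We construct the regularized degree in \S\ref{s33} and prove its properties in \S\ref{s34}. We write $\int$ for the degree on a proper Deligne--Mumford stack.

\subsection{Background on geometric invariant theory}
\label{s31}

Let $X$ be complete with good moduli space $\bar X.$ By \cite[Thm.~4.12]{AHR}, the image of a closed point $x$ has an \'etale neighbourhood in $\bar X$ over which $X$ is $[V/G],$ where $V$ is affine and $G=\Aut(x)$ is reductive and fixes a point over $x.$ We call this a \emph{chart}. Luna \cite{Lun} proved that for a torus $S\subset G$ the map $V^S\git Z_G(S)\to V\git G$ is finite, and that a point of $V^S$ has a closed $Z_G(S)$-orbit if and only if it has a closed $G$-orbit.

\begin{lem}
\label{lem:complete}
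The faces of a complete stack are complete and have finite automorphism groups. Every linear form on\/ $X$ is, \'etale locally on\/ $\bar X,$ the weight of a rational line bundle.
\end{lem}

\begin{proof}
In a chart, $\tilde X_S$ is the union of the stacks $[V^S/Z_G(S)]$ over the conjugacy classes of embeddings of $S.$ A maximal torus of $G$ has finitely many stabilizers in $V,$ so only finitely many conjugacy classes of cocharacters attain a given value of the norm. Hence each $\tilde Z$ is quasi-compact and affine over $X.$ Its good moduli space, which is also that of $Z,$ is finite over $\bar X.$ The face $Z$ carries the quotient norm. The group $\Aut Z$ is finite because it preserves the norm on the cocharacter lattice.

At the center $x$ of a chart, a linear form $\ell$ is given by a rational character of $G.$ This character induces $\ell$ on all components of fixed loci $V^S$ that contain $x.$ Up to conjugation there are finitely many other components. By Luna's results, their images in $V\git G$ are closed and miss the image of $x,$ so we can remove them.
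\end{proof}

A \emph{test} of a point $y\in Y$ is a map $\Theta\to Y$ with $1\mapsto y.$ We evaluate a linear form $\xi$ on a test by restricting to $B\Gm.$ Let $Y^\sst(\xi)$ be the set of points such that $\xi\geqslant0$ on all of their tests.

\begin{dfn}
Let $f\colon Y\to X$ be proper, with $X$ complete. A linear form on $Y$ is \emph{ample} if, \'etale locally on $\bar X,$ it is the Hilbert--Mumford weight of an $f$-ample rational line bundle. We call $Y$ a \emph{model} of $X$ if it is a Borel quotient and has an ample linear form.
\end{dfn}

Surjective models exist by Lemma~\ref{lem:chow}, and fiber products of models are models. By Lemma~\ref{lem:complete}, adding a linear form pulled back from $X$ preserves ampleness. In particular, every linear form is ample if $Y=X.$

\begin{lem}
\label{lem:git}
Let\/ $f\colon Y\to X$ be proper with an ample linear form\/ $\xi.$
\begin{enumerate}
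\item
There are finitely many components of\/ $\Map(B\Gm,Y)$ whose tests suffice to decide semistability for all linear forms.
\item
$Y^\sst(\xi)$ is open and complete. If its stabilizers are finite, it is a proper Deligne--Mumford stack.
\item
Each face\/ $C$ of\/ $Y$ has an ample linear form over the face of\/ $X$ below it. It meets\/ $Y^\sst(\xi)_S$ only if\/ $\xi_C=0.$ In that case\/ $\xi$ descends to an ample form on\/ $C,$ and the intersection is\/ $C^\sst(\xi).$
\item
Let\/ $g\colon Y'\to Y$ be proper, where\/ $Y'$ also has an ample form over\/ $X.$ For each linear form\/ $\xi'$ on\/ $Y'$ and\/ $0<\de\ll1,$
\[
 (Y')^\sst(g^*\xi+\de\xi')=\bigl(g^{-1}Y^\sst(\xi)\bigr)^\sst(\xi').
\]
\end{enumerate}
\end{lem}

\begin{proof}
Tests map to points of $\bar X,$ so we may work over a chart. Then $Y=[V'/G]$ for a closed invariant subscheme $V'\subset\A^m\times\mathbb P^n,$ and a test is a pair $(v,\la)$ for which $\lim_{s\to0}\la(s)v$ exists.

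(a) Conjugate $\la$ into a maximal torus. The limit depends only on $v$ and on the cell containing $\la$ in a finite rational hyperplane arrangement, which we may take to have pointed cells. The value of a linear form on $(v,\la)$ is linear on the closure of the cell. So it suffices to test the edges.

(b) By the Hilbert--Mumford criterion, $Y^\sst(\xi)$ is the GIT semistable locus. Its quotient is projective over $V\git G,$ and the action is proper if all stabilizers are finite \cite{MFK}. The quotients glue, and the norm is pulled back from $X.$

(c) Let $Z$ be the face below $C,$ and let $\mu\in\fs$ be dual to $\xi_C$ under the norm. Then $\langle\mu,-\rangle$ is a linear form on $\tilde Z,$ and $\xi-f^*\langle\mu,-\rangle$ descends to an ample form on $C.$ A point fixed by $S$ has the tests $\pm\la$ for all cocharacters $\la$ of $S,$ so it is unstable unless $\xi_C=0.$ If it is unstable, it is destabilized by a cocharacter commuting with $S,$ by Kempf's theorem \cite{Kem}.

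(d) By (a), the left hand side consists of the points for which $(g^*\xi,\xi')$ is lexicographically nonnegative on all tests. Tests lift along the proper map $g,$ so these points lie over $Y^\sst(\xi).$ It remains to note that a test of a point of $Y^\sst(\xi)$ has $\xi=0$ if and only if it maps into $Y^\sst(\xi),$ as one sees from a nonvanishing invariant section.
\end{proof}

\subsection{Simple walls}
\label{s32}

\begin{prop}
\label{prop:simple}
Let\/ $X$ be complete with stabilizers of dimension at most one, and let\/ $\ell$ be a linear form that is nonzero on all rays. Put\/ $X_\pm=X^\sst(\pm\ell).$ Then
\begin{equation}
\label{eq:simple}
 \int_{X_+}\al-\int_{X_-}\al=\sum_{\text{rays }Z,\ \ell_Z>0}\ \int_Z\partial_Z(\al),\qquad\al\in P_0(X).
\end{equation}
\end{prop}

\begin{proof}
The stacks $X_\pm$ and $Z$ are complete with finite stabilizers, so the integrals make sense. In every chart the identity component of $G$ is trivial or $\Gm.$ Hence the maps $\tilde Z\to X$ are finite, and their images form the closed locus $A$ of points with infinite stabilizer. The complement of $A$ is a Deligne--Mumford stack. Stratifying it by separated stacks and using \eqref{eq:rightexact}, we see that $P_0(X\setminus A)$ is spanned by classes of points. By \eqref{eq:rightexact} and Lemma~\ref{lem:descent}, it suffices to check \eqref{eq:simple} on classes from the stacks $\tilde Z$ and on one lift of the class of each point $x\notin A.$

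For a class from $\tilde Z$ both sides vanish, since $X_\pm$ misses $A$ and the rays of $\tilde Z$ are central. If $x$ is closed, it lies in both $X_+$ and $X_-$ and has no rays, so again both sides vanish.

If $x$ is not closed, a chart shows that its nontrivial tests are the multiples of a single test $g\colon\Theta\to X$ with primitive cocharacter $\la.$ The map $g$ is finite, and we take the lift $g_*[\Theta].$ The point $x$ lies in $X_\pm$ if and only if $\pm\ell(\la)>0,$ so the left hand side is the sign of $\ell(\la).$ The stack $\Theta$ has two rays $\pm\la,$ each a point, and $\partial_{\pm\la}[\Theta]=\Res(\pm1/t)=\pm1.$ So the right hand side is the same sign.
\end{proof}

\subsection{Construction of the degree}
\label{s33}

Let $Y=[W/B]$ be a model. An ample form $\xi$ is \emph{generic} if $\xi_C\neq0$ for the finitely many faces $C$ with nontrivial torus in $\cS(Y).$ The stabilizer of a closed point of $Y^\sst(\xi)$ is a reductive subgroup of $B.$ Its identity component is therefore conjugate to a member of $\cS(Y),$ on which $\xi$ vanishes. So $Y^\sst(\xi)$ is a proper Deligne--Mumford stack for generic $\xi.$

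The characters of $B$ define linear forms on $Y.$ In a finite-dimensional space spanned by these and by some ample forms, the ample forms make up an open convex cone, and each map $\xi\mapsto\xi_C$ is onto $\fs^*.$ Below, \emph{general} refers to such a space.

\begin{prop}
\label{prop:main}
There are unique linear maps\/ $\deg_X\colon P_0(X)\to\Q,$ for all complete stacks with an averaging rule, with the following properties for every model\/ $f\colon Y\to X.$
\begin{enumerate}
\item
If\/ $C$ is a face of\/ $Y$ whose torus is not in\/ $\cS(Y),$ then\/ $\deg\circ f_*=0$ on\/ $P_0(C).$ Here\/ $\deg$ is taken on the face of\/ $X$ below\/ $C.$
\item
For all generic\/ $\xi$ and all\/ $\al\in P_0(Y),$
\begin{equation}
\label{eq:main}
 \int_{Y^\sst(\xi)}\al=\sum_{\text{faces }C\text{ of }Y}\deg\bigl(f_*R_C^Y(\xi)\,\al\bigr).
\end{equation}
\end{enumerate}
\end{prop}

\begin{proof}
We use induction on the largest rank of a torus in a stabilizer of $X.$ This number is smaller for the faces with $S\neq1,$ so the proposition holds for them. The faces with $S=1$ contribute $\deg_X(f_*\al)$ to \eqref{eq:main}. Uniqueness follows by taking a surjective model.

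Let $C$ be a face of $Y$ with torus $S\neq1.$ By Lemma~\ref{lem:git}(c) it is a model of the face below it, and $\cS(C)$ consists of tori $S''/S$ with $S''\in\cS(Y).$ So (a) holds for $C$ by induction, and the sum in
\[
 I_Y(\xi,\al)=\int_{Y^\sst(\xi)}\al-\sum_{C:\,S\neq1}\deg\bigl(f_*R_C^Y(\xi)\,\al\bigr)
\]
is finite. We must show that $I_Y(\xi,\al)$ depends only on $f_*\al.$
\smallskip

\noindent
\emph{Step 1: $I_Y$ does not depend on $\xi.$}
Both terms are constant near a generic form, so it suffices to consider a general segment $\xi_0+s\xi'$ of ample forms. By Lemma~\ref{lem:git}(a) and Lemma~\ref{lem:chains}(a), the terms change at only finitely many points. Let $s=0$ be one of them. As the segment is general, $(\xi_0)_C\neq0$ for all faces with torus in $\cS(Y)$ of rank at least two. Let $D$ run over the rays with torus in $\cS(Y)$ on which $\xi_0$ vanishes, oriented so that $\xi'_D>0.$

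Proposition~\ref{prop:simple} applies to $Y^\sst(\xi_0)$ and $\xi'.$ By Lemma~\ref{lem:git}(c),(d), the first term of $I_Y$ increases at $s=0$ by
\[
 \sum_D\int_{D^\sst(\xi_0)}\partial_D\al.
\]
By \eqref{eq:jump}, the sum in $I_Y$ increases by
\[
 \sum_D\ \sum_{\text{faces }C\text{ of }D}\deg\bigl(f_*R_C^D(\xi_0)\,\partial_D\al\bigr).
\]
The form $\xi_0$ is generic on each model $D.$ So the two expressions agree by the inductive hypothesis \eqref{eq:main}. We may now write $I_Y(\al).$ It does not depend on the presentation of $Y,$ since a form can be chosen generic for two presentations at once.
\smallskip

\noindent
\emph{Step 2: $I_Y\circ g_*=I_{Y'}$ for a morphism $g\colon Y'\to Y$ of models.}
Present $Y'$ by the same group $B,$ and choose general ample forms $\xi$ on $Y$ and $\xi'$ on $Y'.$ We compute $I_{Y'}$ with $g^*\xi+\de\xi'.$ By Lemma~\ref{lem:git}(d), its semistable locus is $g^{-1}Y^\sst(\xi),$ so the first terms agree. As $\xi$ is general, we have $R_{C'}^{Y'}(g^*\xi+\de\xi')=R_{C'}^{Y'}(g^*\xi)$ for the finitely many faces $C'$ that contribute. The sums therefore agree, because $R$ commutes with $g_*.$
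\smallskip

\noindent
\emph{Step 3: Descent.}
Choose a surjective model $Y_0.$ By Step~2 for the two projections of $Y_0\times_XY_0$ and by Lemma~\ref{lem:descent}, $I_{Y_0}$ factors through a linear map $\deg_X$ on $P_0(X).$ For any other model $Y,$ each class in $P_0(Y)$ lifts to $Y\times_XY_0.$ Step~2 then gives $I_Y=\deg_X\circ f_*,$ which is (b).

It remains to prove (a) for $S=1.$ If $1\notin\cS(Y),$ all points of $Y$ have infinite stabilizers, so $Y^\sst(\xi)$ is empty. Moreover, $R_C^Y=0$ for all faces with torus in $\cS(Y),$ by Lemma~\ref{lem:chains}(a). Hence $I_Y=0.$
\end{proof}

\subsection{Proof of Theorem~\ref{thmA}}
\label{s34}

Let $f\colon Y\to X$ be a surjective model. For a face $Z,$ the group $\Aut Z$ acts freely on the components of $Y_S$ above $Z,$ and the orbits are the faces of $Y$ above $Z.$ Since $R$ commutes with pushforward,
\begin{equation}
\label{eq:count}
 \sum_{\text{faces }C\text{ of }Y}\deg\bigl(f_*R_C^Y(f^*\ell)\,\be\bigr)=\sum_{\text{faces }Z\text{ of }X}\frac1{|\Aut Z|}\deg_Z\bigl(R_Z^X(\ell)f_*\be\bigr),
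\end{equation}
and both sums are finite. The same identity holds for $Q,$ and for models that are not surjective.
\smallskip

\noindent
(a) The first claim is Lemma~\ref{lem:git}(b). In \eqref{eq:main} we have $Y^\sst(\xi)=Y,$ and all faces have trivial torus.
\smallskip

\noindent
(b) Completeness was shown in Lemmas~\ref{lem:complete} and \ref{lem:git}(b). We use the same induction as before. Write $\al=f_*\be$ and let $\xi$ be a general ample form on $Y.$ Then $Y_U=f^{-1}(U)$ is a model of $U,$ and $Y_U^\sst(\xi)=Y^\sst(f^*\ell+\de\xi)$ by Lemma~\ref{lem:git}(d). We compute the integral of $\be$ over this stack by \eqref{eq:main} in two ways.

Let $C'$ run over the faces of $Y$ on which $\ell$ vanishes, let $Z'$ be the face below $C',$ and put $\be_{C'}=R^Y_{C'}(\xi)\be.$ By Lemma~\ref{lem:git}(c), the model $Y_U\to U$ gives
\[
 \sum_{C'}\deg_{(Z')^\sst(\ell)}\bigl(f_*\be_{C'}|_{(Z')^\sst(\ell)}\bigr).
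\]
By \eqref{eq:refine}, the model $Y\to X$ gives
\[
 \sum_{C'}\ \sum_{\text{faces }C\text{ of }C'}\deg\bigl(f_*R_C^{C'}(f^*\ell)\,\be_{C'}\bigr).
\]
If $C'$ has a nontrivial torus, its terms in the two sums agree by \eqref{eq:count} and by \eqref{eq:wc} for $Z'.$ Hence the remaining terms agree. By \eqref{eq:count}, this is \eqref{eq:wc} for $X.$
\smallskip

\noindent
(c) The models of Lemma~\ref{lem:central} have $1\notin\cS(Y).$ Apply Proposition~\ref{prop:main}(a).
\smallskip

\noindent
(d) Take a product $Y_1\times Y_2$ of surjective models and a general form $\xi_1+\xi_2.$ The semistable locus is a product, so the left hand side of \eqref{eq:main} is multiplicative. All members of $\cS(Y_1\times Y_2)$ are product tori. For these,
\[
 R^{Y_1\times Y_2}_{C_1\times C_2}(\xi_1+\xi_2)(\be_1\times\be_2)=R^{Y_1}_{C_1}(\xi_1)\be_1\times R^{Y_2}_{C_2}(\xi_2)\be_2.
\]
Indeed, by Lemma~\ref{lem:chains}(a), Proposition~\ref{prop:residue}(a) and induction on the rank, both sides have the same jumps, and for a product rule they have the same average. By induction on the rank of the stabilizers, all terms of \eqref{eq:main} with nontrivial torus are multiplicative. So the remaining term is multiplicative too.
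\smallskip

\noindent
(e) Insert \eqref{eq:Q} into \eqref{eq:main} and use \eqref{eq:count} for $Q.$ The result says that the functionals $\sum_Z|\Aut Z|^{-1}\deg_Z\circ\,Q_Z^{Z'},$ on $X$ and on its faces $Z',$ satisfy \eqref{eq:main} for the second rule and general $\xi.$ This determines them.\qed

\section{Invariant classes and homological Lie brackets}
\label{s4}

We compute the residues of virtual classes in \S\ref{s41}. In \S\ref{s42} we recall Joyce's coefficients and show that they can be prescribed by an averaging rule. Theorem~\ref{thmC} is deduced in \S\ref{s43}.

\subsection{Proof of Theorem~\ref{thmB}}
\label{s41}

By Kinjo \cite{Kin}, pushforward to a good moduli space preserves weights. For complete $X$ it follows that $H^j(X)$ has weights $\leqslant j,$ so cap product with any cohomology class preserves $P(X).$ The virtual class is algebraic, hence pure. So \eqref{eq:inv} is well defined, and the Deligne--Mumford case follows from Theorem~\ref{thmA}(a).

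We give the faces the derived structure of the mapping stack. The tangent complex of $\tilde Z$ is the weight zero part of $T_X|_{\tilde Z}$; see \cite{HL}. Hence $\tilde Z$ and $Z$ are quasi-smooth. For a ray, let $N=\bigoplus_{w\neq0}N_w$ be the moving part, and let $\pi\colon\tilde Z\to Z$ be the gerbe.

If $\pi$ is trivial, then $H^*(\tilde Z)=H^*(Z)[t].$ A complex of weight $w\neq0$ is the twist of a complex $\vartheta$ on $Z,$ and it has the invertible Euler class $\sum_j(wt)^{\rk\vartheta-j}c_j(\vartheta).$ We put $\rho_Z(\eta)=\Res(\eta|_{\tilde Z}/e(N)).$

For a general gerbe and a class $\theta$ of weight one, Upmeier \cite[Thm.~1.1]{Upm} constructs an operation $\pi_!^\theta\colon H^*(\tilde Z)\to H^*(Z)$ that is natural under pullback and equals $\Res(\eta\,e(\theta))$ on trivial gerbes. Other weights reduce to this case. Let $m>0$ be a common multiple of the weights of $N.$ Using Adams operations, $\theta=-\sum_w\psi^{m/w}N_w$ has weight one on the rigidification of $\tilde Z$ by $\mu_m,$ which has the same rational cohomology. We define
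\[
 \rho_Z(\eta)=\frac1m\prod_w\Bigl(\frac mw\Bigr)^{\rk N_w}\,\pi_!^\theta(\eta|_{\tilde Z}).
\]
Since $e(\psi^kN_w)=k^{\rk N_w}e(N_w),$ this becomes $\Res(\eta/e(N))$ after any pullback that trivializes the gerbe.
\smallskip

\noindent
(a) Let $\mathcal D\to X\times\A^1$ be the derived deformation to the normal bundle of the affine morphism $\tilde Z\to X$; see \cite{HKR}. Its fiber over $s\neq0$ is $X,$ and its fiber over $0$ is the total space $q\colon\mathbf N\to\tilde Z$ of $N.$ Locally on $X,$ we can embed $\tilde Z$ in $X\times\A^n,$ and then $\mathcal D$ is affine over the quotient of $X\times\A^n\times\A^1$ by $\mathbb G_a^n.$ So $\mathcal D$ has affine diagonal. It is quasi-smooth over $\A^1,$ since its fibers are.

The canonical map $Z\times\A^1\to\mathcal D_{\Gm}$ is an open immersion on each derived fiber, hence an open immersion. The residue of $\eta\cap[\mathcal D]^\vir$ is a class on $Z\times\A^1,$ and its Gysin pullbacks to $0$ and $1$ agree by homotopy invariance. By Proposition~\ref{prop:residue}(a), we may therefore replace $X$ by $\mathbf N,$ whose virtual class is $q^!\pi^![Z]^\vir.$ We show more generally that
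\begin{equation}
\label{eq:linearcase}
 \partial_Z\bigl(\eta\cap q^!\pi^!\be\bigr)=\rho_Z(\eta)\cap\be,\qquad\be\in P(Z).
\end{equation}

Both sides commute with pushforward along proper base changes of $Z.$ By Lemmas~\ref{lem:descent} and \ref{lem:central}, we may assume that $\tilde Z=[W/B],$ where $\la$ is central and acts trivially on $W,$ and that $N$ is a complex $N^{-1}\to N^0\to N^1$ of vector bundles with nonzero weights. The gerbe is then trivial.

Now $\mathbf N$ is the quotient by $N^{-1}$ of the derived zero locus $\mathbf K\subset N^0$ of the second differential. By Proposition~\ref{prop:residue}(b), we may pull back to $\mathbf K$ if we multiply by $e(N^{-1}).$ Pushing forward from $\mathbf K$ to the total space of $N^0$ produces the factor $e(N^1).$ On this total space, $i_*^{-1}$ divides a pulled back class by $e(N^0),$ by \eqref{eq:smooth}. So the left hand side of \eqref{eq:linearcase} is
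\[
 \Res\Bigl(\eta\,\frac{e(N^{-1})\,e(N^1)}{e(N^0)}\Bigr)\cap\be=\rho_Z(\eta)\cap\be.
\]

\noindent
(b) Apply \eqref{eq:wc} to $\eta\cap[X]^\vir$ and use (a) for each residue in turn.\qed

\subsection{Joyce's coefficients}
\label{s42}

Consider the free Lie algebra on $x_1,\ldots,x_n$ modulo the monomials with a repeated letter. It is the nilpotent Lie algebra $\fg=\bigoplus_I\Lie(I),$ graded by the nonempty subsets $I\subset\{1,\ldots,n\}.$ For $\ell\in\Q^n,$ put $\ell(I)=\sum_{i\in I}\ell_i.$ The sign of $\ell(I)$ splits $\fg$ into three subalgebras $\fg_-,\fg_0,\fg_+,$ and there is a unique factorization
\begin{equation}
\label{eq:factor}
 \exp(x_1+\cdots+x_n)=g_-\,g_0\,g_+,\qquad\log g_0=\sum_{\ell(I)=0}U_I(\ell),
\end{equation}
with $g_\pm\in\exp\fg_\pm$ and $U_I(\ell)\in\Lie(I).$ The element $U_I(\ell)$ depends only on $\ell|_I.$ Write $U_n$ for $U_{\{1,\ldots,n\}}.$

Equation \eqref{eq:factor} is the Harder--Narasimhan identity which Joyce's coefficients solve \cite{Joy08}. Thus his coefficient $U(\al_1,\ldots,\al_n;\tau_0,\tau)$ is the coefficient of the word $x_1\cdots x_n$ in $U_n(\ell(\al_1),\ldots,\ell(\al_n)).$ The coefficients $\tilde U$ are obtained by rewriting the resulting sum in left-nested brackets. So the right hand side of \eqref{eq:GJT} is
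\begin{equation}
\label{eq:RHS}
 \sum_{n\geqslant1}\frac1{n!}\sum_{\al_1+\cdots+\al_n=\al}U_n\bigl(\ell(\al_1),\ldots,\ell(\al_n)\bigr)\bigl([M_{\al_1}]_\inv,\ldots,[M_{\al_n}]_\inv\bigr).
\end{equation}

The factorization for $\ell+\de\xi$ is obtained by factoring $g_0$ according to the sign of $\xi.$ For $\ell(I)=\xi(I)=0,$ this gives
\begin{equation}
\label{eq:Urefine}
 U_I(\ell+\de\xi)=\sum U_k\bigl(\xi(J_1),\ldots,\xi(J_k)\bigr)\bigl(U_{J_1}(\ell),\ldots,U_{J_k}(\ell)\bigr),
\end{equation}
summed over the unordered partitions $I=J_1\sqcup\cdots\sqcup J_k$ with all $\ell(J_i)=0.$ Directly from \eqref{eq:factor}, $U_2(s,-s)=\frac12\operatorname{sgn}(s)[x_1,x_2].$ Hence $U_I$ is a step function whose only jumps are
\begin{equation}
\label{eq:Ujump}
 [U_J,U_{I\setminus J}]\quad\text{across the wall }\xi(J)=0,\text{ towards }\xi(J)>0.
\end{equation}

\begin{lem}
\label{lem:span}
For a partition\/ $\varpi=\{I_1,\ldots,I_k\}$ of\/ $\{1,\ldots,n\}$ with\/ $k<n,$ let\/ $U_\varpi=\bigotimes_jU_{I_j},$ viewed as a step function on\/ $\{\xi\mid\xi(I_j)=0\text{ for all }j\}.$ There is a linear functional\/ $\nu$ on step functions with\/ $\nu(1)=1$ and\/ $\nu(U_\varpi)=0.$
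\end{lem}

\begin{proof}
We claim that the values of $U_I$ span $\Lie(I),$ and that for $|I|\geqslant2$ already their differences do. This follows by induction from \eqref{eq:Ujump}, because $\xi|_J$ and $\xi|_{I\setminus J}$ vary independently on the wall and $\Lie(I)=\sum_J[\Lie(J),\Lie(I\setminus J)].$ Consequently the differences of values of $U_\varpi$ span $\bigotimes_j\Lie(I_j).$ A linear combination of the coordinate functions of $U_\varpi$ that is constant must therefore be zero. So $1$ is not in their span.
\end{proof}

\subsection{Proof of Theorem~\ref{thmC} and Corollary~\ref{corD}}
\label{s43}

\begin{ass}
\label{ass:linear}
Let $\cB$ be a $\C$-linear abelian category with an additive class function to an abelian group $K,$ such that only the zero object has class zero. We assume the following.
\begin{enumerate}
\item
The objects of $\cB$ are the $\C$-points of a derived Artin stack $M=\coprod_{\al\in K}M_\al.$ Direct sum defines a commutative monoid structure $\Phi$ on $M,$ and scalars define a compatible action of $B\Gm.$ For $\al\neq0,$ the quotient of $M_\al$ is $M^\pl_\al.$
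\item
$\Map(BS,M)$ is the derived stack of objects graded by the characters of $S,$ and maps $\Theta\to M$ are $\Z$-filtered objects of $\cB.$
\item
There is a perfect complex $\cE$ on $M\times M,$ biadditive for $\Phi$ and of weights $(-1,1),$ such that $T_M$ is the restriction of $\cE[1]$ to the diagonal. It has constant rank $\chi(\al,\be)$ on $M_\al\times M_\be.$
\item
Each $M_\al$ is quasi-smooth and of finite type with affine diagonal, and it has a proper good moduli space.
\end{enumerate}
\end{ass}

Conditions (a)--(c) express that $M$ is a moduli stack of objects with $\Ext$ complex $\cE.$ The class $\theta=\cE_{12}^\vee+\cE_{21}$ has weight one on the gerbe $\pi\colon(M_\al\times M_\be)/B\Gm\to M_\al^\pl\times M_\be^\pl,$ where $\Gm$ scales the first object. Let $\pi^!_\theta$ be the transpose of $\pi_!^\theta.$ By \cite[Thm.~1.5]{Upm},
\begin{equation}
\label{eq:bracket}
 [u,v]=(-1)^{\chi(\al,\be)}\Phi_*\pi_\theta^!(u\times v)
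\end{equation}
is a graded Lie bracket on $H_*(M^\pl).$ The symmetrized Euler form is even, so the parity of a class is that of its homological degree.
\smallskip

\noindent
\emph{Step 1: Faces and residues.}
The charts show that only finitely many classes $\be$ occur as nonzero summands of objects of class $\al.$ No nontrivial nonnegative combination of them is zero, so there is an additive map $r\colon K\to\Q$ that is positive on all of them. Then $\sum_wr(E_w)w^2$ is a norm on $M_\al.$ With the quotient norm, $M^\pl_\al$ is complete.

Let $X$ be a finite product of stacks $M^\pl_\be.$ A face $Z$ decomposes the objects into $n$ nonzero weight spaces in total, and its torus $S$ is contained in the quotient $\hat S$ of $\Gm^n$ by the scalars of the factors. Call $Z$ \emph{split} if $S=\hat S.$ A split face is a component of a product $\prod_iM^\pl_{\al_i},$ and its automorphisms permute the factors. A face that is not split has a central ray, so its degree vanishes by Theorem~\ref{thmA}(c).

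The subtori of $\hat S$ that give split faces $Z_\varpi$ correspond to the partitions $\varpi$ of $\{1,\ldots,n\}$ that refine the partition into factors of $X.$ Suppose that $S_{i-1}\subset S_i$ is a step in a chain, where $S_i$ is split and $S_{i-1}$ is not. Then both tori have the same weight spaces, so the ray is central and its residue vanishes. Hence the chains in a split face with nonzero iterated residue consist of split faces.

A step in such a chain divides one object into two, and $\la$ scales the first of these. Here $N=-\cE_{12}-\cE_{21},$ so $1/e(N)=(-1)^{\rk\cE_{12}}e(\theta).$ By Theorem~\ref{thmB}(a), the residue acts on the classes $\eta\cap[Z_\varpi]^\vir$ through the transpose of \eqref{eq:bracket}.
\smallskip

\noindent
\emph{Step 2: The operators $R.$}
Call a rule on $X$ a \emph{Joyce rule} if $\nu(U_\varpi)=0$ for every split face $Z$ and every $Z_\varpi$ with a smaller torus. Joyce rules exist by Lemma~\ref{lem:span}, since this condition is preserved by averaging over permutations. They induce Joyce rules on split faces, and a product of Joyce rules is a Joyce rule.

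By the Jacobi identity, an element $u\in\bigotimes_j\Lie(I_j)$ defines a map $H_*(Z)\to H_*(Z_\varpi).$ Write $u^*$ for its transpose. We claim that for a Joyce rule and all $\ell,$
\begin{equation}
\label{eq:RisU}
 R_Z^{Z_\varpi}(\ell)\bigl(\eta\cap[Z_\varpi]^\vir\bigr)=U_\varpi(\ell)^*(\eta)\cap[Z]^\vir.
\end{equation}
We use induction on the difference of the ranks. As step functions, both sides have the same jumps, by Step~1, \eqref{eq:jump} and \eqref{eq:Ujump}, and both have average zero. This proves \eqref{eq:RisU} for general $\ell.$ For arbitrary $\ell,$ compare \eqref{eq:refine} with the tensor product of the identities \eqref{eq:Urefine} for the blocks of $\varpi.$ Their left hand sides agree. Their right hand sides are sums over the same partitions, and all terms except the one for $\varpi$ itself agree by induction. The remaining term is \eqref{eq:RisU}.
\smallskip

\noindent
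\emph{Step 3: The classes.}
Consider two Joyce rules and a split face $Z$ with nontrivial torus. By Step~1, only split faces occur in \eqref{eq:Q}. By \eqref{eq:RisU} and induction on the rank, $Q_Z^X$ vanishes on all classes $\eta\cap[X]^\vir.$ The other faces have degree zero. So Theorem~\ref{thmA}(e) shows that $[X]_\inv$ is the same for all Joyce rules.

We define $[M_\al]_\inv$ to be this class for $X=M_\al^\pl.$ It satisfies Theorem~\ref{thmC}(a) by Theorem~\ref{thmB}. Using a product rule, Theorem~\ref{thmA}(d) and the K\"unneth theorem, we also find
\begin{equation}
\label{eq:product}
 \bigl[M^\pl_{\al_1}\times\cdots\times M^\pl_{\al_n}\bigr]_\inv=[M_{\al_1}]_\inv\times\cdots\times[M_{\al_n}]_\inv.
\end{equation}

\noindent
\emph{Step 4: Wall-crossing.}
Let $\ell(\al)=0.$ Then $\sum_ww\,\ell(E_w)$ defines a linear form on $X=M^\pl_\al.$ Its value on a filtration $(E_{\geqslant w})$ is $\sum_w\ell(E_{\geqslant w}),$ so $X^\sst(\ell)=M(\ell)^\pl_\al.$ By Lemma~\ref{lem:git}(b), $M(\ell)$ again satisfies Assumption~\ref{ass:linear}, and a Joyce rule restricts to a Joyce rule on it.

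Now apply Theorem~\ref{thmB}(b). Only split faces contribute. Summing over them with the weights $1/|\Aut Z|$ is the same as summing over the components of all ordered products $M^\pl_{\al_1}\times\cdots\times M^\pl_{\al_n}$ with the weights $1/n!.$ By \eqref{eq:RisU} and \eqref{eq:product}, the result is \eqref{eq:RHS}. This proves Theorem~\ref{thmC}.
\smallskip

For Corollary~\ref{corD}, let $\cB$ be the abelian category of $\sigma_0$-semistable objects of a fixed phase. The vanishing of the higher $\Ext$ groups makes its moduli stack quasi-smooth, so Assumption~\ref{ass:linear} holds. Let $\mathcal Z$ be the central charge of $\sigma.$ By the local finiteness of walls \cite[\S9]{Bri}, if $\sigma$ is close to $\sigma_0,$ then the $\sigma$-semistable objects of class $\al$ are, up to shift, the $\ell$-semistable objects of $\cB$ for $\ell(\be)=-\operatorname{Im}(\mathcal Z(\be)/\mathcal Z(\al)).$ Both this condition and the coefficients depend only on the signs of $\ell$ on finitely many classes. So we may take $\ell$ rational and apply Theorem~\ref{thmC}.\qed

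\appendix
\section{Two facts about proper covers}
\label{sA}

The first fact is the analogue for pure homology of Kimura's exact sequence for Chow groups \cite{Kim}.

\begin{proof}[Proof of Lemma~\textup{\ref{lem:descent}}]
The surjectivity of $f_*$ on lowest weight parts is classical for algebraic spaces. It follows for quotient stacks by approximation, and in general by stratification and \eqref{eq:rightexact}. Let $\be\in P(Y)$ with $f_*\be=0.$

Suppose first that $X$ is smooth. By resolution of singularities and surjectivity, we may assume that $Y$ is smooth. Choose $h\in H^*(Y)$ such that $h\cap[Y]$ is pure and pushes forward to $[X].$ Let $f^!\be$ be the refined pullback of $\be$ along $p_1,$ and put $\ga=p_2^*h\cap f^!\be.$ By base change, $p_{1*}\ga=\be$ and $p_{2*}\ga=h\cap f^!f_*\be=0.$

In general we may assume that $X$ is reduced. Choose a resolution $X'\to X$ that is an isomorphism outside a nowhere dense closed substack $A,$ and let $E$ be the preimage of $A.$ The Mayer--Vietoris sequence gives an exact sequence
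\[
 P(E)\longrightarrow P(A)\oplus P(X')\longrightarrow P(X).
\]
Lift $\be$ to $(\be_A,\be')\in P(Y_A)\oplus P(Y_{X'}).$ Its image in the middle group comes from $P(E),$ hence from $P(Y_E).$ After changing the lift, we may therefore assume that $f_*\be_A=0$ and $f_*\be'=0.$ The claim follows from the smooth case and Noetherian induction.
\end{proof}

The second fact is a form of Chow's lemma. Results of this kind, obtained by flattening, are due to Rydh. We include a proof of the version used here.

\begin{proof}[Proof of Lemma~\textup{\ref{lem:chow}}]
We may assume that $X$ is integral. Choose a smooth surjection $p\colon U\to X$ from an affine scheme. Then $p$ is affine, and the algebra $p_*\cO_U$ is generated by a coherent subsheaf $F.$ Let $\bar U$ be the closure of $U$ in $\operatorname{Proj}\Sym(F\oplus\cO_X).$ It is flat over a dense open substack of $X,$ and there it defines a section of the relative Hilbert scheme of $\bar U.$ Let $X'$ be the closure of this section. It is integral, and projective and surjective over $X.$

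The universal family $\bar p\colon\bar U'\to X'$ is flat. Its complement of the hyperplane at infinity is closed in $U'=U\times_XX'$ and contains a dense open part of this reduced scheme, so it equals $U'.$ Hence $p_*\cO_{U'}$ is the colimit of the sheaves $V_n=\bar p_*\cO(n),$ which are vector bundles for large $n.$

Let $L$ be relatively ample for $X'\to X.$ Then $p^*L$ is ample on $U'.$ If $G$ is coherent on $X',$ then $p^*(G\otimes L^k)$ is generated by finitely many sections for large $k.$ Each of them is a section of $G\otimes L^k\otimes V_n$ for some $n,$ that is, a map $V_n^\vee\otimes L^{-k}\to G.$ On $U',$ we recover the section by evaluating this map on the tautological section of $p^*V_n^\vee.$ So these maps are jointly surjective, and $X'$ has the resolution property.

By Totaro--Gross \cite{Tot,Gro}, $X'=[W/\mathrm{GL}_m]$ with $W$ quasi-affine. For a Borel subgroup $B,$ the flag bundle $Y=[W/B]$ has the required properties.
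\end{proof}

\end{document}
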